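# Reflections, resonances, and Teichmüller components

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Toledo's theorem, a representation of a cocompact Fuchsian group in $\mathrm{PU}(n,1)$ with maximal Toledo invariant is faithful and discrete, and it preserves a complex geodesic. We prove that, in genus zero, faithfulness and discreteness persist below the maximum. They hold whenever the Toledo invariant misses the maximum by less than a fixed multiple of an explicit *resonance gap* of the cone angles. For $n=2$, we show that this bound is sharp up to the constant and has no analogue in positive genus.

We also construct, in every $\mathrm{PU}(p,q)$ with $pq>1$, entire connected components of Zariski dense, faithful, and discrete representations of Fuchsian groups. In $\mathrm{PU}(n,1)$, such components are formed by arbitrarily long relations between complex reflections, and they map properly onto Teichmüller space with Grassmannian fibres.

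## 1. Introduction

Let $V$ be a complex linear space with a hermitian form of signature $(p,q)$. For $(p,q)=(n,1)$, the group $\mathrm{PU}\,V$ acts on the complex hyperbolic space $\mathrm BV$ of negative points, taken with holomorphic curvature $-1$. A nonisotropic point $x$ and a unitary number $\zeta$ define the complex reflection
$$R(x,\zeta):v\mapsto v+(\zeta-1)\frac{\langle v,x\rangle}{\langle x,x\rangle}x .$$

Throughout, $\Gamma$ is a cocompact Fuchsian group of signature $(g;m_1,\dots,m_k)$. Its Euler characteristic is $\chi<0$, its Teichmüller space is $\mathcal T$, and $c_i\in\Gamma$ is the rotation by $2\pi/m_i$ at the $i$th cone point.

- A connected component of $\mathrm{Hom}(\Gamma,\mathrm{PU}\,V)$ is called *Teichmüller* if all its points are faithful and discrete.

The classical examples in $\mathrm{PU}(n,1)$ come from Toledo's theorem [Tol]. The Toledo invariant satisfies $\tau\le|\chi|$, and equality forces $\Gamma$ to act on a complex geodesic as a Fuchsian group. These examples are never Zariski dense.

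Anan'in [Ana] studied relations between reflections of order $2$ in $\mathrm{PU}(2,1)$ and asked for those that stay faithful and discrete under bendings. He conjectured that certain relations of length five, the pentagons, fill Teichmüller components, and he suspected a phenomenon akin to Toledo's. We show that such a phenomenon exists in every dimension and for relations of arbitrarily large length.

The idea is the following. Cone points allow the difference $|\chi|-\tau$ to be positive and very small. A representation is then close to a maximal one on average. It can be far from maximal only inside a thin collar, and only if the normal rotation along that collar has an eigenvalue near $1$. On a sphere, these rotations are dictated by the cone points.

To make this precise, let $\varrho:\Gamma\to\mathrm{PU}(n,1)$, $n\ge2$, and write $\|t\|$ for the distance from $t$ to $\mathbb Z$.

- The *defect* of $\varrho$ is $\varepsilon:=|\chi|-\tau(\varrho)$.

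- We say that $\varrho$ has *type* $u=(u_1,\dots,u_k)$, $u_i\in\mathrm U(n-1)$, if the derivative of $\varrho(c_i)$ at a fixed point is conjugate to $e^{2\pi i/m_i}\oplus u_i$ for every $i$. The type is *scalar* if each $u_i$ is a number $e^{2\pi i\nu_i}$. Reflections in hyperplanes and in points correspond to $\nu_i=0$ and $\nu_i=1/m_i$.

- For $S\subset\{1,\dots,k\}$, put $\chi_S:=1-\sum_{i\in S}(1-1/m_i)$. Let $\delta_S$ be the least $\|t\|$ such that $e^{2\pi it}$ is an eigenvalue of $e^{-\pi i\chi_S}\prod_{i\in S}u_i$, where each $u_i$ runs over its conjugacy class. For $g=0$, the *resonance gap* $\delta$ is the minimum of $\delta_S$ over $1\le|S|\le k-2$. For any $g$, we write $\delta_0$ for the minimum of $1/2$ and the $\delta_S$ with $|S|=1$.

For a scalar type, $\delta_S=\|\sum_{i\in S}\nu_i-\chi_S/2\|$. The defect and the type are constant on connected components. Our main result is the following.

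**1.1. Theorem.** *There is a constant $c>0$, depending only on $n$, with this property. If $g=0$ and $\varrho:\Gamma\to\mathrm{PU}(n,1)$ has type $u$ and defect $\varepsilon<c\delta$, then $\varrho$ is faithful and convex cocompact. It has a unique equivariant minimal surface, and $\mathrm BV/\varrho\Gamma$ is diffeomorphic to the normal orbibundle of this surface.*

**1.2. Theorem.** *Let $g=0$, let the type be scalar, and let $0<\varepsilon<c\delta$. Put $h:=2k-4-k'$, where $k'$ is the number of indices with $\nu_i\equiv0$ or $\nu_i\equiv1/m_i$. Representations of this type and defect exist iff*
$$h\ge n-1\qquad\text{and}\qquad\sum_i\nu_i\equiv\frac\chi2+\frac{(n+1)\varepsilon}{2n-2}\pmod1 .$$
*They then form a single Teichmüller component, and all of them are Zariski dense. Modulo conjugation, this component admits a proper continuous map onto $\mathcal T$ whose fibres are homeomorphic to the Grassmannian $\mathrm{Gr}(n-1,\mathbb C^h)$.*

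**1.3. Corollary.** *Let $k\ge n+3$ be even and let $m$ be large. Consider the relations $R(x_1,\zeta_1)\cdots R(x_k,\zeta_k)=1$ in $\mathrm{PU}(n,1)$, where $x_i$ is negative and $\zeta_i=e^{-2\pi i/m}$ for $i\le k/2$, while $x_i$ is positive and $\zeta_i=e^{2\pi i/(m+1)}$ for $i>k/2$. Modulo conjugation, the relations of defect $\frac{(n-1)k}{2(n+1)m(m+1)}$ form a nonempty connected space of dimension $2n(k-n-2)$. Each of them gives a faithful, convex cocompact, and Zariski dense representation.*

In particular, no sequence of bendings destroys the discreteness of these relations. The resonance gap cannot be dispensed with.

**1.4. Theorem.** *Let $n=2$, $0<\varepsilon<c\delta_0$, and $\sum_i\nu_i\equiv\chi/2+3\varepsilon/2\pmod1$. The representations of this type and defect form at most one component. Such a component exists and is not Teichmüller in each of the following cases:*

- *$g>0$;*
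- *$g=0$ and $\sum_{i\in S}\nu_i-\chi_S/2\in(\varepsilon/2,\varepsilon)+\mathbb Z$ for some $S$ such that $\chi_S<0$ and $\chi_{S^c}<0$.*

*Theorem 1.1 is false for $n=2$ and $c>4/3$.*

The mechanism also works in arbitrary signature.

**1.5. Theorem.** *Let $pq>1$. For every large odd $k$, there is an $m$ such that the group of signature $(0;m,\dots,m)$ with $k$ cone points has a Teichmüller component in $\mathrm{PU}(p,q)$ consisting of Zariski dense projective Anosov representations. Its Toledo invariant is not maximal, and its dimension tends to infinity with $k$.*

For closed surface groups, the known Teichmüller components come from positivity [Wie]. In $\mathrm{PU}(p,q)$ with $p\ne q$, they are the maximal ones, which are not Zariski dense [BIW]. Hitchin components of orbifolds are treated in [ALS]. We have not found components like ours in the literature.

The closest earlier results are these. Bronstein [Bro] constructed individual almost-Fuchsian representations of surface groups in $\mathrm{PU}(2,1)$ with nearly maximal Toledo invariant. Botós and Franco [BFr] found an open set of discrete pentagons, and Botós and Grossi [BGr] found discrete families for triangle groups. Falbel and Parker [FaP] classified the faithful discrete type-preserving representations of the modular group. The papers [Fil] and [BDL] obtain Anosov representations from special Higgs bundles.

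Several ingredients are borrowed. The description of minimal surfaces by Higgs bundles follows Loftin and McIntosh [LMc]. The almost-Fuchsian argument in 4.3 goes back to Uhlenbeck [Uhl]. Choosing weights so that a block of the Higgs field must vanish is an idea of Tholozan and Toulisse [ThT], who extended the compact components of Deroin and Tholozan [DTh]. The new step is Proposition 3.3, an estimate that is uniform over the whole of $\mathcal T$.

We do not compute $c$, and we do not classify all Teichmüller components. The pentagons of [Ana] do not satisfy the hypothesis of Theorem 1.1.

## 2. Harmonic maps of rank one

In this section, we recall some facts on harmonic maps and compute the defect when one block of the Higgs field has rank one.

A point $X\in\mathcal T$ is regarded as a hyperbolic orbifold $\mathbb H^2/\Gamma$ with area form $dA$, tangent bundle $T$, and canonical bundle $K=T^*$. Bundles on $X$ are $\Gamma$-equivariant bundles on $\mathbb H^2$. A line bundle has *weight* $w$ at the $i$th cone point if $c_i$ acts on its fibre by $e^{2\pi iw}$. Its degree is congruent to the sum of its weights modulo $1$, and every such degree occurs. The weights of $T$ are the $1/m_i$. A zero of order $l$ at the $i$th cone point counts as $l/m_i$.

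Let $\mathcal X$ be the space of conjugacy classes of reductive representations $\Gamma\to\mathrm{PU}\,V$. An equivariant harmonic map $f$ from $\mathbb H^2$ to the symmetric space splits the trivial bundle with fibre $V$ as $V_+\oplus V_-$. Changing the sign of the form on $V_-$ gives the *harmonic metric*. The flat connection is $\nabla+\Phi+\Phi^*$, where $\nabla$ is unitary and preserves $V_\pm$, and $\Phi$ consists of holomorphic maps
$$\Phi_+:V_-\to V_+\otimes K,\qquad\Phi_-:V_+\to V_-\otimes K .$$
The map $f$ is weakly conformal iff $\mathrm{tr}\,\Phi_-\Phi_+=0$. We then call $(X,\varrho)$ a *conformal pair*.

Although $\Gamma$ acts on $V$ only projectively, curvatures and Hom-bundles descend to $X$. For an invariant subbundle $Y$ with the induced unitary connection, we write $i$ times its curvature as $\Theta(Y)\,dA$ and put $\deg Y:=\frac1{2\pi}\int_X\mathrm{tr}\,\Theta(Y)\,dA$. In every signature, $\tau=2\deg V_-$, and we keep the notation $\varepsilon=|\chi|-\tau$.

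**2.1. Standard facts.** These are usually stated for surface groups. They pass to $\Gamma$ by working equivariantly on a finite Galois cover.

(A) Every $(X,\varrho)\in\mathcal T\times\mathcal X$ has an equivariant harmonic map [Cor]. Along a convergent sequence in $\mathcal T\times\mathcal X$, the representations and the harmonic maps converge, the latter smoothly, after conjugating and passing to a subsequence.

(B) For fixed $X$, the space $\mathcal X$ is homeomorphic to the moduli space of polystable Higgs bundles $(V_+,V_-,\Phi)$, taken up to tensoring with line bundles. Stability is tested on $\Phi$-invariant subbundles compatible with the splitting [Hit], [Sim1], [BGG].

(C) For every $X$, each component of $\mathcal X$ contains a $\varrho$ such that $(X,\varrho)$ is conformal. It is obtained as a limit of the Higgs bundles with fields $t\Phi$ as $t\to0$ [Hit], [Sim2].

(D) Let $s_1\ge s_2\ge\cdots$ denote singular values. A representation is *projective Anosov* iff $\log(s_1/s_2)(\varrho\gamma)$ grows at least linearly with the word length of $\gamma$ [KLP], [BPS]. Such representations of $\Gamma$ are faithful and discrete, and they form an open set [GuW]. For $q=1$, they are the faithful convex cocompact ones. Their energy is proper on $\mathcal T$ [Lab], so each reductive one belongs to a conformal pair.

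**2.2. Decomposition.** Assume that $\tau>0$ and that $\Phi_+$ has rank at most $1$ everywhere. The latter is automatic for $q=1$. Since $\Theta(V_-)=\Phi_+^*\Phi_+-\Phi_-\Phi_-^*$, we have $\Phi_+\ne0$.

Let $F'\subset V_-$ be the saturated kernel of $\Phi_+$ and let $E\subset V_+$ be its saturated image. Write orthogonally $V_-=L\oplus F'$ and $V_+=E\oplus F$. The off-diagonal $(1,0)$-blocks of the flat connection are
$$\beta:L\to E,\qquad\eta:E\to L,\qquad\gamma:F\to L,\qquad\gamma':E\to F',\qquad\theta:F\to F',$$
which come from $\Phi$, and the second fundamental forms
$$\sigma:E\to F,\qquad\sigma':F'\to L$$
of the holomorphic subbundles $E$ and $F'$. The $(0,1)$-blocks are the adjoints, with a minus sign for $\sigma$ and $\sigma'$. The form $\beta$ is a nonzero holomorphic section of $K\otimes\mathrm{Hom}(L,E)$. Let $z$ be the number of its zeros.

We measure $(1,0)$-forms by $i\alpha\wedge\bar\alpha=|\alpha|^2dA$. The diagonal blocks of the flatness equation are
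$$\Theta(L)=|\beta|^2-|\eta|^2-|\gamma|^2+|\sigma'|^2,\qquad\Theta(E)=-|\beta|^2+|\eta|^2-|\sigma|^2+|\gamma'|^2,$$
$$\Theta(F)=\sigma\sigma^*+\gamma^*\gamma+\theta^*\theta,\qquad\Theta(F')=-\sigma'^*\sigma'-\gamma'\gamma'^*-\theta\theta^* .$$

Put $\psi:=(\sigma,\gamma,\sigma',\gamma',\theta)$. For a conformal pair, $\eta=0$. The off-diagonal blocks then say that $\gamma$ and $\gamma'$ are holomorphic, and that $\bar\partial\sigma$, $\bar\partial\sigma'$, $\bar\partial\theta$ are signed sums of $\theta^*\gamma'$, $\gamma\theta^*$, $\gamma'\sigma^*$, $\sigma'^*\gamma$. Thus
$$\bar\partial\psi=Q(\psi),$$
where $Q$ is a parallel real quadratic map. It does not involve $\beta$.

**2.3. Lemma.** *We have $\varepsilon=z+\deg F-\deg F'$. In particular, $z\le\varepsilon$ and $\int_X|\psi|^2dA\le2\pi\varepsilon$.*

**Proof.** Counting the zeros of $\beta$ gives $\deg L-\deg E=|\chi|-z$. As $\deg V_++\deg V_-=0$, we get $\tau=\deg V_--\deg V_+=|\chi|-z+\deg F'-\deg F$. The rest follows from the formulae for $\Theta(F)$ and $\Theta(F')$. ∎

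**2.4. Lemma.** *Let $q=1$, let $\varrho$ have type $u$, and let $\varepsilon<2\delta_0/3$. Then $z=0$, and $c_i$ acts on $\mathrm{Hom}(L,F)$ by $u_i$.*

**Proof.** Since $z<1$, a zero of $\beta$ must be at a cone point, with order $l$ such that $l/m_i\le\varepsilon$. The weight of $\mathrm{Hom}(L,E)$ there is $(l+1)/m_i\not\equiv1/m_i$. So $e^{2\pi i(l+1)/m_i}$ is an eigenvalue of $u_i$. This gives $\delta_0\le(l+\frac12)/m_i\le3\varepsilon/2$, a contradiction.

Hence $\mathrm{Hom}(L,E)\simeq T$. The last claim follows because $\mathrm{Hom}(L,V_+)$ is the tangent space of $\mathrm BV$. ∎

**2.5. Lemma.** *Let $g=0$, $z=0$, and $\varepsilon<1$. Suppose that the $c_i$ act on $\mathrm{Hom}(L,F)$ by scalars. Then $\mathrm{Hom}(L,F)\simeq N^{\oplus(p-1)}$ for a line bundle $N$ with $|\deg N-\chi/2|\le3\varepsilon/2$. The analogous statement holds for $F'$. If $q=1$, then $\deg N=\frac\chi2+\frac{(n+1)\varepsilon}{2n-2}$.*

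**Proof.** After tensoring with a line bundle, $\mathrm{Hom}(L,F)$ descends to $\mathbb P^1$. So it is a sum of line bundles whose degrees differ by integers. As $\Theta(F)\ge0$, the corresponding quotient line bundles of $F$ have nonnegative degrees. Their sum is at most $\varepsilon<1$, so they are all equal.

It remains to use $\deg N=\deg F/(p-1)-\deg L$ and $2\deg L=|\chi|-\deg F-\deg F'$. For $F'$, use subbundles and $\Theta(F')\le0$. ∎

## 3. The estimate

In this section, we turn the integral bound of Lemma 2.3 into a pointwise one. We assume that $g=0$. Constants called $C$ depend only on $\dim V$.

**3.1. Lemma.** *Let $\mathcal E$ be a bundle on $X$ with a unitary connection and $\Theta(\mathcal E)=\kappa+P$, where $\kappa$ is a real constant. Let $D\subset X$ be a disc with no cone points on $\partial D$, and let $S$ be its set of cone points. Denote by $w_i$ the action of $c_i$ on the fibre. Then the holonomy along $\partial D$ is within $\int_D\|P\|\,dA$ of*
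$$e^{i\kappa\,\mathrm{Area}\,D}\prod_{i\in S}w_i^{-1}$$
*for suitable conjugates of the $w_i$.*

**Proof.** Tensoring with a line bundle on $D$, we may assume $\kappa=0$. The holonomy along a shrinking circle around a cone point tends to $w_i^{-1}$. Remove the interiors of such circles and cut along disjoint arcs that join them to the base point. This leaves a disc without cone points.

As a loop sweeps out a disc, the derivative of its holonomy is an integral of unitary conjugates of the curvature. So the holonomy around this disc is within $\int_D\|P\|\,dA$ of $1$. ∎

**3.2. Lemma.** *There are absolute constants $r_0\in(0,1)$, $J_0$, and $C$ with the following property. Let $r\le r_0$, and let $x\in\mathbb H^2$ avoid the axes and fixed points of nontrivial elements of $\Gamma$. Suppose that the number $J$ of elements moving $x$ by less than $2r$ is at least $J_0$. Then the image of $x$ lies on a simple closed curve of length at most $Cr/J$ that bounds a disc $D\subset X$ with*
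$$1\le|S|\le k-2,\qquad|\mathrm{Area}\,D+2\pi\chi_S|\le C/J .$$

**Proof.** Take $2r_0$ below the Margulis constant. The $J$ elements then preserve a common axis or fix a common point.

In the first case, let $a$ be the primitive translation along the axis, and let $H$ be the equidistant curve through $x$. In the second, the stabilizer of the point has order $m\ge J$. Let $a$ be the rotation by $2\pi/m$, and let $H$ be the circle through $x$.

Let $\lambda$ be the length of $H/\langle a\rangle$. The part of $H$ within distance $4r$ of $x$ has length at most $Cr$. So at most $1+Cr/\lambda$ powers of $a$ move $x$ by less than $4r$. If half-turns preserve the axis, the products of those among the $J$ elements with a fixed one of them are such powers. Hence $J\le2+Cr/\lambda$. For large $J_0$, this gives $\lambda\le Cr/J<2r$.

Suppose that $b\in\Gamma$ and that $bH$ meets $H$. Then $a$ and $bab^{-1}$ move a common point by less than $2r$, so they generate an elementary group. Thus $b$ preserves the axis or the centre. A half-turn would carry $H$ to the other side of the axis, so $b\in\langle a\rangle$. Therefore $H/\langle a\rangle$ is a simple closed curve in $X$ that avoids the cone points.

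In the first case, each side of the curve contains at least two cone points because $a$ has infinite order. Its total geodesic curvature is at most $\lambda$ in absolute value. In the second case, the curve surrounds one cone point, and its total geodesic curvature is at most $\lambda+2\pi/m$. The Gauss–Bonnet formula finishes the proof. ∎

Now consider a conformal pair as in 2.2, with $z=0$. Let $c_i$ act by $u_i$ on $\mathrm{Hom}(L,F)$ and by $u_i'$ on $\mathrm{Hom}(L,F')$. Define $\delta$ as in the introduction, but using the eigenvalues of all three operators
$$e^{-\pi i\chi_S}\prod_{i\in S}u_i,\qquad e^{-\pi i\chi_S}\prod_{i\in S}u_i',\qquad\prod_{i\in S}(u_i'\otimes\bar u_i).\tag{$*$}$$
For $q=1$, only the first one is present. Put $M:=\max|\psi|^2$.

**3.3. Proposition.** *There is a $c>0$, depending only on $\dim V$, such that $\varepsilon<c\delta$ implies*
$$M\le C\varepsilon/\delta,\qquad\big|2|\beta|^2-1\big|\le M,\qquad|\nabla\beta|+|\nabla\psi|\le C\sqrt M .$$

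**Proof.** We may assume $M>0$.

*Curvature.* Put $e^{2\varphi}:=2|\beta|^2$. As $\beta$ is holomorphic and has no zeros,
$$\Delta\varphi=-1+\Theta(L)-\Theta(E)=e^{2\varphi}-1+R,\qquad|R|\le|\psi|^2 .$$
The maximum principle gives $|e^{2\varphi}-1|\le M$. Multiply the equation by smooth increasing approximations of $\mathrm{sign}\,\varphi$ and integrate. This gives
$$\int_X|e^{2\varphi}-1|\,dA\le\int_X|R|\,dA\le2\pi\varepsilon .$$
So $\Theta(L)$, $\Theta(E)$, $\Theta(F)$, $\Theta(F')$ differ from the constants $\frac12,-\frac12,0,0$ by at most $CM$ pointwise and by at most $C\varepsilon$ in $L^1(X)$.

*Gradient.* Put $r:=r_0/\sqrt{1+M}$. Rescale a disc of radius $r$ in $\mathbb H^2$ to unit size, and divide $\psi$ by $\sqrt M$. The section, the curvature, and the coefficients of $Q$ become bounded by $C$. In the radial gauge, so does the connection matrix.

The interior estimate for $\bar\partial$ bounds $\psi$ in $W^{1,4}$ on a smaller disc. Differentiating the equation and commuting derivatives, we get $|\bar\partial\nabla^{1,0}\psi|\le C(|\psi|+|\nabla\psi|)$. So $\nabla^{1,0}\psi$ is bounded in $W^{1,4}\subset L^\infty$ on a still smaller disc. Scaling back, we obtain
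$$|\nabla\psi|\le C\sqrt M/r\tag{1}$$
everywhere.

*Mass.* Choose a point $x$ that avoids the axes and fixed points, at which one of the five components of $\psi$, say $\psi_0$, satisfies $|\psi_0(x)|^2\ge M/6$. By (1), the integral of $|\psi|^2$ over the disc of radius $r$ about $x$ is at least $Mr^2/C$. This disc covers $X$ with multiplicity at most $J$, where $J$ is as in Lemma 3.2. By Lemma 2.3,
$$\frac M{1+M}\le CJ\varepsilon .\tag2$$

*Holonomy.* We claim that $J\le C/\delta$. As $\delta\le1/2$, we may assume $J\ge J_0$. Take the disc $D$ of Lemma 3.2. Apply Lemma 3.1 to the bundle of which $\psi_0$ is a section, with the factor $K$ included. The data are as follows.

| $\psi_0$ | $\kappa$ | $w_i$ |
|---|---|---|
| $\sigma$ | $3/2$ | $e^{-4\pi i/m_i}u_i$ |
| $\gamma$ | $3/2$ | $e^{-2\pi i/m_i}\bar u_i$ |
| $\gamma'$ | $3/2$ | $e^{-4\pi i/m_i}u'_i$ |
| $\sigma'$ | $3/2$ | $e^{-2\pi i/m_i}\bar u'_i$ |
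| $\theta$ | $1$ | $e^{-2\pi i/m_i}u'_i\otimes\bar u_i$ |

Note that $\chi_S\equiv\sum_{i\in S}1/m_i\pmod1$. So, in each row, $e^{-2\pi i\kappa\chi_S}\prod w_i^{-1}$ has the eigenvalues of one of the operators $(*)$, or their complex conjugates. Hence the holonomy along $\partial D$ is within $C(\varepsilon+1/J)$ of a unitary operator $U$ with $|Uv-v|\ge4\delta|v|$ for all $v$.

On the other hand, $\partial D$ has length at most $Cr/J$. By (1), the holonomy moves $\psi_0(x)$ by at most $C\sqrt M/J$. Therefore $\delta\le C(\varepsilon+1/J)$, which proves the claim when $c$ is small.

Now (2) gives $M\le C\varepsilon/\delta$ for small $c$. In particular $M\le1/2$, and (1) gives $|\nabla\psi|\le C\sqrt M$. Finally, $|\varphi|+|\Delta\varphi|\le CM$ implies $|d\varphi|\le CM$, and $\nabla\beta=2\partial\varphi\otimes\beta$. ∎

## 4. From the estimate to components

In this section, we prove Theorem 1.1. We decrease $c$ finitely many times. In particular, $\varepsilon<|\chi|/3$ will always hold, since $|\chi|\ge1/42$.

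**4.1. Lemma.** *In the setting of Proposition 3.3, for small $c$,*
$$\log(s_1/s_2)(\varrho a)\ge\tfrac14\,\mathrm{dist}(x,ax)\qquad\text{for all }a\in\Gamma,\ x\in\mathbb H^2,$$
*where the singular values refer to the harmonic metric at $x$.*

**Proof.** Along a unit speed geodesic, choose parallel unitary frames of $L$, $E$, $F$, $F'$. Then change the phase of the frame of $E$ so that $\beta$ is positive on the velocity vector. By Proposition 3.3, flat sections satisfy $\dot v=(A+B(t))v$. Here $A$ is a constant hermitian matrix with eigenvalues $\frac12,0,\dots,0,-\frac12$, and $\|B\|\le C\sqrt M\le\frac1{100}$.

Let $v_1$ be the component of $v$ in the top eigenline of $A$. The cone $|v-v_1|\le|v_1|$ is forward invariant, and in it $|v_1|$ grows at rate at least $\frac12-\frac2{100}$. Norms in $\Lambda^2V$ grow at rate at most $\frac12+\frac2{100}$. So the transport over time $t$ satisfies
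$$\log(s_1/s_2)=2\log s_1-\log(s_1s_2)\ge t/4 .\qquad∎$$

**4.2. Proposition.** *Let $\mathcal C$ be a component of $\mathcal X$. Suppose that every conformal pair $(X,\varrho)$ with $\varrho\in\mathcal C$ satisfies the inequality of Lemma 4.1. Then every $\varrho\in\mathcal C$ is projective Anosov and belongs to a conformal pair.*

**Proof.** Let $\mathcal A\subset\mathcal C$ consist of the representations that belong to a conformal pair. It is nonempty by (C). By the hypothesis and (D), it is exactly the set of projective Anosov points of $\mathcal C$, so it is open.

Let $(X_j,\varrho_j)$ be conformal pairs with $\varrho_j\to\varrho$ in $\mathcal C$. Apply Lemma 4.1 to the powers of $a\in\Gamma$. It shows that the translation length of $a$ on $X_j$ is at most $4\log|\lambda_1/\lambda_2|(\varrho_ja)$, where $\lambda_1,\lambda_2$ are the two eigenvalues of largest modulus.

So the length of each element is bounded along the sequence, and a subsequence of the $X_j$ converges to some $X\in\mathcal T$. By (A), the pair $(X,\varrho)$ is conformal. Thus $\mathcal A$ is closed, and $\mathcal A=\mathcal C$. ∎

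**4.3. Proof of Theorem 1.1.** A representation in $\mathrm{PU}(n,1)$ with $\tau>0$ fixes no point at infinity, so it is reductive. Every conformal pair in its component satisfies the hypotheses of Proposition 3.3, by Lemma 2.4. By Lemma 4.1 and Proposition 4.2, $\varrho$ is faithful and convex cocompact and has a conformal harmonic map $f$.

Up to a constant factor, $df=\beta+\gamma^*$. By Proposition 3.3, $f$ is a nearly isometric immersion with $|\nabla df|\le C\sqrt M$. For small $c$, it is $2$-Lipschitz and parameterizes a complete minimal surface $Y$ whose second fundamental form has norm at most $1/4$.

The curvature of $\mathrm BV$ is at most $-1/4$. So, for every $y\in\mathrm BV$, the function $\cosh(\mathrm{dist}(y,\cdot)/2)$ has Hessian at least $\frac14\cosh-\frac18\sinh\ge\frac18$ on $Y$. It therefore has exactly one critical point, which is nondegenerate. It follows that $Y$ is embedded and that its normal exponential map is a diffeomorphism.

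For uniqueness, take a geodesic of length $t>0$ that leaves $Y$ orthogonally. Let $\pm\lambda$ be the principal curvatures of $Y$ in its direction, so $|\lambda|\le1/4$. Put
$$a:=\tfrac12\coth(t/2),\qquad b:=\frac1{2\sinh(t/2)},\qquad\text{so that }a^2-b^2=\tfrac14 .$$
Consider an orthogonal variation with initial vector $w=(w_1,w_2)\in TY$, written in the principal directions, and final vector $v$. We compare $v$ and $w$ by parallel transport. The second variation of length is at least
$$a(|w|^2+|v|^2)-2b\langle w,v\rangle-\lambda(w_1^2-w_2^2).$$
Minimize over $w$. We find that the trace of the Hessian of $\mathrm{dist}(\cdot,Y)$ on any $2$-plane orthogonal to the geodesic is at least
$$2a-\frac{b^2}{a-\lambda}-\frac{b^2}{a+\lambda}=\frac{2a(\frac14-\lambda^2)}{a^2-\lambda^2}>0 .$$

Another conformal pair for $\varrho$ gives an embedded minimal surface $Y'$ on which $\Gamma$ acts cocompactly. By the above, $\mathrm{dist}(\cdot,Y)$ cannot have a positive maximum on $Y'$. So $Y'=Y$, and the two marked conformal structures coincide. ∎

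## 5. Reflections and Grassmannians

In this section, $q=1$ and the type is scalar. We describe the conformal pairs and prove Theorems 1.2 and 1.4 and Corollary 1.3.

**5.1. Proposition.** *Let $g=0$ or $n=2$, let $0<\varepsilon<c\delta_0$, and fix $X$. The conformal pairs $(X,\varrho)$ of the given type and defect correspond bijectively to the pairs $(N,U)$. Here $N$ is a holomorphic line bundle with weights $\nu_i$ and degree $\frac\chi2+\frac{(n+1)\varepsilon}{2n-2}$, and $U$ is an $(n-1)$-dimensional subspace of*
$$H_N:=H^1(T\otimes N^*)\oplus H^0(K\otimes N^*).$$
*Moreover, $\dim H_N=4g-4+2k-k'$.*

**Proof.** Tensor the Higgs bundle with $L^*$, so that it becomes $\mathcal O\oplus W$. By Lemmas 2.4 and 2.5 (the splitting is trivial for $n=2$), we have an extension
$$0\to T\xrightarrow{\ \beta\ }W\to N\otimes\mathbb C^{n-1}\to0 .$$
By conformality, $\Phi_-$ factors through a map $\gamma:N\otimes\mathbb C^{n-1}\to K$.

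The extension class and $\gamma$ together form a linear map $A:\mathbb C^{n-1}\to H_N$. Isomorphism classes of the data correspond to the maps $A$ up to $\mathrm{GL}(n-1)$. The slope of $\mathcal O\oplus W$ is $\mu=(\chi+\varepsilon)/2<0$, and $\deg N=\mu+\varepsilon/(n-1)$.

If $A$ has a kernel, then $N$ lifts to a subbundle of $W$ killed by $\Phi$, which is destabilizing. Suppose that $A$ is injective. We check stability on the three kinds of invariant subbundles.

- The subbundle is $\mathcal O\oplus W'$ with $T\subset W'\ne W$ and $j:=\mathrm{rk}\,W'/T$. Its degree is at most $\chi+j\deg N<(j+2)\mu$.

- The subbundle is $W'\supset T$, of rank $j$. Its degree is at most $\chi+(j-1)\deg N\le(j+1)\mu<j\mu$.

- The subbundle $W'\subset W$ has rank $j$, is killed by $\Phi$, and does not contain $T$. The minors of $W'\to N\otimes\mathbb C^{n-1}$ are sections of $N^j\otimes(\det W')^*$, not all zero. The weights of this line bundle are $0$ or $\nu_i-1/m_i$. If a nonzero minor has a zero, the computation in Lemma 2.4 shows that the degree of this bundle is at least $2\delta_0/3>\varepsilon$. Then $\deg W'<j\mu$. Otherwise all the minors are constant, and $W'$ maps isomorphically onto $N\otimes U_0$ for a subspace $U_0\ne0$. Then $A$ vanishes on $U_0$, which is impossible.

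So the Higgs bundle is polystable iff $A$ is injective. By (B), the correspondence is given by $U:=\mathrm{im}\,A$.

Both $N$ and $T\otimes N^*$ have negative degree, so $H^1(K\otimes N^*)=H^0(T\otimes N^*)=0$. With braces denoting fractional parts, the Riemann–Roch formula gives
$$\dim H_N=2|\chi|-\sum_i\big(\{-1/m_i-\nu_i\}-\{1/m_i-\nu_i\}\big).$$
The $i$th summand equals $1-2/m_i$ if $\nu_i\equiv0$ or $\nu_i\equiv1/m_i$. It equals $-2/m_i$ otherwise. ∎

**5.2. Proof of Theorem 1.2.** In genus zero, $N$ exists iff the stated congruence holds, and it is then unique. The existence criterion follows from Proposition 5.1 and (C).

Send $\varrho$ to the conformal structure of its minimal surface. This map is continuous by uniqueness and the proof of Proposition 4.2. It is proper because the maps $f$ are $2$-Lipschitz. Its fibre over each $X$ is homeomorphic to $\mathrm{Gr}(n-1,H_N)$ by Proposition 5.1 and (B). A proper map onto $\mathcal T$ with connected fibres has a connected source.

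Suppose that $\varrho$ is not Zariski dense. It fixes no point at infinity, so it preserves a proper totally geodesic subspace [ChG]. This subspace is complex because $\tau\ne0$, and it contains the image of $f$. Its orthogonal complement in $V$ is then a flat direct summand of $F$, of degree $0$. But a summand of $F$ of rank $j>0$ has degree $j\varepsilon/(n-1)>0$. ∎

**5.3. Proof of Corollary 1.3.** Suppose that $S$ contains $s$ indices of negative points and $s'$ indices of positive ones. Then
$$\sum_{i\in S}\nu_i-\frac{\chi_S}2=\frac{|S|-1}2+\frac12\Big(\frac sm-\frac{s'}{m+1}\Big).$$
For even $|S|$, this is close to $\frac12$ modulo $1$. For odd $|S|$, we have $s\ne s'$. Hence $\delta\ge1/(4m)$ for large $m$.

On the other hand, $\sum_i\nu_i-\chi/2\equiv\frac k{4m(m+1)}$. So the stated $\varepsilon$ satisfies the congruence, and $\varepsilon/\delta\to0$ as $m\to\infty$. Theorem 1.2 applies with $h=k-4$.

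At a Zariski dense point, the dimension of $\mathcal X$ is the sum of the dimensions of the conjugacy classes of the $\varrho(c_i)$, minus $2\dim\mathrm{PU}\,V$. Here this is $2nk-2n(n+2)$. ∎

**5.4. Proof of Theorem 1.4.** By Proposition 5.1, the conformal pairs over a fixed $X$ are parameterized by a projective bundle over a torsor of the Jacobian. This space is connected. By (B) and (C), there is at most one component.

We build representations out of hyperbolic cone surfaces. Take such a surface, of Euler characteristic $\chi'<0$, and let its holonomy act on a complex geodesic, whose normal bundle has curvature $-1/2$. Prescribe normal rotations $2\pi\nu$ at the cone points. By Lemma 3.1, they define a representation in $\mathrm{PU}(2,1)$ iff $\sum\nu\equiv\chi'/2\pmod1$.

Let $g>0$. Cut the orbifold along a nonseparating curve and collapse each boundary circle to a cone point of angle $2\pi\alpha$, where $\alpha:=\varepsilon/2$. Give both new points the normal rotation $-2\pi\alpha$. The condition $\sum\nu_i-2\alpha\equiv(\chi+2\alpha)/2$ holds by hypothesis.

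Both new generators have tangent eigenvalues $e^{\pm2\pi i\alpha}$. So one is conjugate to the inverse of the other, and the representation extends to $\Gamma$. An equivariant map that collapses the curve to the fixed point shows that $\tau=|\chi|-2\alpha=|\chi|-\varepsilon$.

Let $g=0$, and write $\sum_{i\in S}\nu_i-\chi_S/2\equiv\varepsilon-\alpha/2$ with $0<\alpha<\varepsilon$. Put $\alpha':=\varepsilon-\alpha$. Cut along a curve surrounding $S$.

Close the side containing $S$ with a cone point of angle $2\pi\alpha$ and normal rotation $-2\pi\alpha'$. Close the other side with angle $2\pi\alpha'$ and normal rotation $-2\pi\alpha$. Both pieces are hyperbolic, since $\chi_S,\chi_{S^c}\le-1/6$, and both congruences hold. The two new generators are mutually inverse up to conjugation, so the pieces amalgamate. Again $\tau=|\chi|-\varepsilon$.

In both cases, an element of infinite order has elliptic image. So the representation is not both faithful and discrete.

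Finally, take $k=4$, all $m_i$ equal to a large multiple $m$ of $6$, and
$$\nu=\big(\tfrac16,\ \tfrac13+\tfrac2m,\ \tfrac16,\ \tfrac13+\tfrac2m\big).$$
Then $\varepsilon=4/(3m)$ satisfies the congruence, $\delta=1/m$, and $S=\{1,2\}$ falls under the second case. ∎

## 6. Arbitrary signature

In this section, we prove Theorem 1.5. The new point is that the condition $\mathrm{rk}\,\Phi_+\le1$ is no longer automatic. We choose the weights so that it is both open and closed.

Let $k\ge2(p+q)+6$ be odd, and let all the $m_i$ equal a multiple $m$ of $2k$. We fix odd positive integers $a,a'$, to be specified below, and take $m$ large. Put
$$\nu_i:=\tfrac12,\qquad\nu_i':=\tfrac12+\tfrac1k\qquad(i<k),$$
$$\nu_k:=\tfrac12+\tfrac{k+a}{2m},\qquad\nu_k':=\tfrac12+\tfrac1k+\tfrac{k-a'}{2m}.$$
There are line bundles $N$ and $N'$ with these weights and with
$$\deg N=\frac\chi2+\frac a{2m},\qquad\deg N'=\frac\chi2-\frac{a'}{2m}.$$

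As $m\to\infty$, the three operators $(*)$ tend to $-1$, $-e^{2\pi i|S|/k}$, and $e^{2\pi i|S|/k}$. Since $k$ is odd, $\delta\ge1/(3k)$ for large $m$.

If $\min(p,q)=1$, Theorem 1.2 with the weights $\nu_i$ already gives the result. So let $p,q\ge2$.

**6.1. A starting point.** Consider the bundle
$$N^{\oplus(p-1)}\oplus\mathcal O\oplus T\oplus N'^{\oplus(q-1)},\qquad V_+:=N^{\oplus(p-1)}\oplus T,\qquad V_-:=\mathcal O\oplus N'^{\oplus(q-1)} .$$
The Higgs field maps each of the four summands to the next one. It is given by $p-1$ independent sections of $K\otimes N^*$, by the identity $\mathcal O\to T\otimes K$, and by $q-1$ independent sections of $K^2\otimes N'$. These sections exist: by Riemann–Roch, both spaces have dimension at least $k/2-3$.

Let $\mu$ be the slope of the bundle. Then
$$x:=\deg N-\mu=\frac{(q+1)a+(q-1)a'}{2m(p+q)},\qquad y:=\mu-\deg N'=\frac{(p-1)a+(p+1)a'}{2m(p+q)} .$$
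We choose $a,a'$ so that $x/y\ne j'/j$ for all $0<j<p$ and $0<j'<q$. This is possible because $x/y$ is a nonconstant fractional linear function of $a/a'$.

Stability can be tested on invariant subbundles graded by the four summands [Sim1]. We measure degrees relative to $\mu$.

Suppose that the subbundle does not contain $\mathcal O$. Its part in $N^{\oplus(p-1)}$ is killed by $\Phi$, so it is zero or nonconstant. In the latter case, its degree is at most $(p-1)x-1<0$. Its other nonzero parts also have negative degree.

Suppose that the subbundle contains $\mathcal O$, and hence $T$. A nonzero quotient of $N^{\oplus(p-1)}$ has positive degree. A nonzero quotient of $N'^{\oplus(q-1)}$ that kills the image of $T$ is nonconstant, so its degree is at least $1-(q-1)y>0$.

Thus the Higgs bundle is stable. It defines a point of $\mathcal X$ with defect $\varepsilon=(p-1)x+(q-1)y=O(1/m)$. Let $\mathcal C$ be the component of this point. For large $m$, we have $\varepsilon<c\delta$.

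**6.2. Lemma.** *For every $(X,\varrho)\in\mathcal T\times\mathcal C$, the map $\Phi_+$ has rank $1$ everywhere, and*
$$\mathrm{Hom}(L,F)\simeq N^{\oplus(p-1)},\qquad\mathrm{Hom}(L,F')\simeq N'^{\oplus(q-1)} .$$

**Proof.** The pairs with $\mathrm{rk}\,\Phi_+\le1$ form a nonempty closed subset of the connected space $\mathcal T\times\mathcal C$. Take such a pair.

By Lemma 2.3, $z\le\varepsilon$. So $\beta$ can vanish only at cone points, and the weights of $\mathrm{Hom}(L,E)$ lie in $[1/m,1/m+\varepsilon]$. Up to a common shift, $c_i$ has weights $1/m,\nu_i$ on $V_+$ and weights $0,\nu_i'$ on $V_-$. Of the four differences, only $1/m-0$ lies in this interval modulo $1$.

Hence $z=0$, and $\mathrm{Hom}(L,F)$ and $\mathrm{Hom}(L,F')$ have the scalar weights $\nu_i$ and $\nu_i'$. Lemma 2.5 gives the stated isomorphisms, since a line bundle in genus zero is determined by its weights and degree.

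It remains to prove that the subset is open. The bundle $K\otimes N\otimes N'^*$ has degree $k-2+O(1/m)$, and each of its weights is $1-1/k+O(1/m)$. So its invariant sections are those of $\mathcal O_{\mathbb P^1}(-1)$, and
$$H^0\big(K\otimes\mathrm{Hom}(F',F)\big)=0 .$$

For a nearby pair, $\Phi_+^*\Phi_+$ has a simple top eigenvalue everywhere, by (A). Define $L$ as its eigenline, $E$ as the image of $L$, and $F',F$ as the orthogonal complements. Then $\Phi_+$ is block diagonal.

The diagonal blocks of $\bar\partial\Phi_+=0$ say that the block $F'\to F\otimes K$ is holomorphic for the induced connections. These connections are close to the original ones. The vanishing of $H^0$ is an open condition, so this block is zero. ∎

**6.3. Proof of Theorem 1.5.** By Lemma 6.2, Proposition 3.3, Lemma 4.1, and Proposition 4.2, every $\varrho\in\mathcal C$ is projective Anosov and belongs to a conformal pair with $M$ small. We use this pair to prove Zariski density.

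We first show that finite index subgroups act irreducibly. A subspace invariant under such a subgroup gives a flat subbundle of a harmonic bundle on a closed surface. Its orthogonal projection $\Pi$, taken in the harmonic metric, is therefore flat and commutes with $\nabla$, $\Phi$, and $\Phi^*$.

As $M$ is small, $L$ is the top eigenline of $\Phi^*\Phi$. So $\Pi$ acts on $L$ by the constant $0$ or $1$. The same then holds on the $\Gamma$-invariant subspace $U\subset V$ spanned by all the fibres of $L$. It suffices to show that $U=V$.

The subbundle $U$ is invariant under $\nabla$, $\Phi$, and $\Phi^*$, so it contains $E$. Its image under the involution that is $\pm1$ on $V_\pm$ has the same invariance. This image is therefore flat and contains $L$, so it equals $U$.

Hence $U^\perp$ is the sum of parallel summands of $F$ and $F'$, of some ranks $j<p$ and $j'<q$. Being flat, it has degree $0$. This means $jx=j'y$, so $j=j'=0$ by the choice of $a,a'$.

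Thus the complexified Lie algebra $\mathfrak h\subset\mathfrak{sl}\,V$ of the Zariski closure is irreducible. The weights of $\varrho(c_1)$ are $0,\frac1m,\frac12,\frac12+\frac1k$. Write $V=\ell\oplus V'$, where $\ell$ is the eigenline of weight $\frac1m$ and $V'$ is the sum of the other eigenspaces.

Modulo $\frac1{2k}$, the adjoint action of $\varrho(c_1)$ has weight $\frac1m$ on $\mathrm{Hom}(V',\ell)$, weight $-\frac1m$ on $\mathrm{Hom}(\ell,V')$, and weight $0$ on the diagonal blocks. These are distinct for large $m$. So $\mathfrak h$ is the sum of its intersections with the three spaces.

Write $\mathfrak h\cap\mathrm{Hom}(\ell,V')=\mathrm{Hom}(\ell,U')$. Then $\ell\oplus U'$ is $\mathfrak h$-invariant, so $U'=V'$. Dually, $\mathfrak h\supset\mathrm{Hom}(V',\ell)$. These two spaces generate $\mathfrak{sl}\,V$, so $\varrho$ is Zariski dense.

In particular, all points of $\mathcal C$ are irreducible. So the representations in these conjugacy classes form a whole component of $\mathrm{Hom}(\Gamma,\mathrm{PU}\,V)$. Its Toledo invariant is positive and less than $|\chi|$. By the count in 5.3, its dimension grows linearly with $k$. ∎
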